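\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem*{introtheorem}{Theorem}
\newtheorem*{introcorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem*{nctheorem}{Theorem}

\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\noi}{\noindent}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\sbl}{\vskip 3pt}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Matsusaka's Big Theorem is Doubly Exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}
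\maketitle
\setcounter{section}{-1}

\section*{Introduction}

In this paper we determine the order of growth of the constant in
Matsusaka's big theorem. The effective bounds of Siu and Demailly, which
say how large a multiple of an ample divisor is needed to embed a smooth
projective variety, are doubly exponential in the dimension. We show that
this is unavoidable. Specifically, we construct smooth complex $n$-folds
carrying an ample divisor $L$, with $L^n$ and $|K_X\cdot L^{n-1}|$ at most
$d$, such that $mL$ has base points and non-zero higher cohomology for
every $m$ up to $d^{2^{cn}}$. Here $c>0$ is an absolute constant. Thus
Matsusaka's theorem has the complexity of the ideal membership problem,
rather than that of the Nullstellensatz.

We first recall the history of the question and its bearing on the
geometric Nullstellensatz of Ein and Lazarsfeld. Next come the statements
and an outline of the proof, and finally some illustrations.

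\subsection*{Background}

Degree bounds for polynomials of degree $d$ in $n$ variables tend to come
in two sizes. For the Nullstellensatz, Brownawell \cite{Br} and Koll\'ar
\cite{Ko} replaced the doubly exponential estimates of classical
elimination theory by bounds of the order of $d^n$. For membership in an
arbitrary ideal, Mayr and Meyer \cite{MM} showed that no such improvement
is possible: degrees of the order of $d^{2^{cn}}$ really occur. Their
examples are highly non-reduced, and one has come to associate doubly
exponential behavior with bad singularities.

Ein and Lazarsfeld \cite{EL} extended the effective Nullstellensatz to an
arbitrary smooth projective variety $X$ of dimension $n$ with an ample
divisor $L$. All their orders of vanishing are bounded by $(n+1)L^n$. One
constant is left unspecified, however. In part (b) of their Corollary,
division of sections of $kL$ is obtained for $k\gg0$, the proof requiring
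that
\begin{equation}
(k-n-1)L-K_X \quad\text{be ample.} \tag{EL}
\end{equation}
On projective space this costs nothing. In general, finding a $k$ for which
(EL) holds is the heart of the following older problem.

Consider all pairs $(X,L)$ as above with
\begin{equation}
L^n\le d,\qquad |K_X\cdot L^{n-1}|\le d. \tag{*}
\end{equation}
Matsusaka's big theorem \cite{Ma}, in the form given to it by Koll\'ar and
Matsusaka \cite{KM}, asserts that there is a least integer $m(n,d)$ such
that $mL$ is very ample for all these pairs and all $m\ge m(n,d)$. The
first explicit bound is due to Siu \cite{Siu1}. It is a power of $d$ with
exponent of the order of $4^n$. Demailly \cite{De} reduced the order of the
exponent to $3^n$, and Siu \cite{Siu2} reduced it to $2^n$. Each of these
results gives, for $d\ge2$ and an absolute constant $C$,
\begin{equation}
m(n,d)\le d^{\,2^{Cn}}. \tag{SD}
\end{equation}
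For surfaces there is a quadratic bound of Fern\'andez del Busto
\cite{FdB}. We refer to \cite{La}, \S 10.2, for an exposition.

The source of the double exponential is easy to locate. One makes $mL-K_X$
big with $m$ linear in $d$. To make it nef one descends through a chain of
base loci, whose degrees are raised to a power at every step. This is much
like the loss that Brownawell and Koll\'ar were able to avoid. Moreover the
adjoint divisors $K_X+mL$ are free for a value of $m$ that is polynomial in
$n$ and independent of $d$ \cite{AS}. So one might well have expected a
singly exponential bound, and we know of no earlier example that rules one
out.

\subsection*{Set-up and Statements.}

Fix once and for all $c=10^{-4}$.

\begin{introtheorem}
There is an integer $n_0$ with the following property. For every
$n\ge n_0$ and every $d\ge n^{20n}$, there exist a smooth complex
projective variety $X$ of dimension $n$ and an ample divisor $L$ on $X$
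such that:
\begin{enumerate}
\item[(i).] $L^n\le d$ and $|K_X\cdot L^{n-1}|\le d$.
\sbl
\item[(ii).] Some curve in $X$ lies in the base locus of $|mL|$ for every
$m$ in the range
\[ 1\le m\le d^{\,2^{cn}}. \]
\item[(iii).] For every $m$ in this range there is an $i>0$ with
$H^i(X,\OO_X(mL))\ne0$.
\end{enumerate}
\end{introtheorem}

Combining this with (SD), and with the theorem of Angehrn and Siu recalled
in (0.3), one arrives at the

\begin{introcorollary} Let $n$ and $d$ be as in the Theorem.
\begin{enumerate}
\item[(a).] The optimal constant in Matsusaka's theorem satisfies
\[ d^{\,2^{cn}}\ \le\ m(n,d)\ \le\ d^{\,2^{Cn}}. \]
The same inequalities hold if very ampleness is replaced by global
generation.
\sbl
\item[(b).] On the variety $X$ of the Theorem, $kL-K_X$ is not nef for any
integer $k$ with $0\le k\le d^{\,2^{cn}}-n^2$.
\end{enumerate}
\end{introcorollary}

\noi For (b), note that if $kL-K_X$ were nef then $(k+n^2)L$ would be
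free. We stress that what is determined here is the shape of the bound, and
not the constant in the top exponent. We have chosen the shortest argument
rather than the best $c$, and the gap between $2^{cn}$ and Siu's $2^n$
remains open.

The idea of the proof is that nef thresholds can be added and composed by
taking fibre products over $\PP^1$. The arithmetic model is Sylvester's
\[ 1-\tfrac12-\tfrac13-\tfrac17-\tfrac1{43}-\cdots, \]
which after $n$ terms is positive but doubly exponentially small. The
difficulty is to introduce large denominators without making the
intersection numbers large. We do so by hiding them in the \emph{moduli} of
a surface of fixed numerical type.

In \S 1 we attach to each Farey interval a blow-up of the plane at ten
points, with two elliptic pencils and a prescribed $(-2)$-curve. In a
suitable plane of divisor classes, the positive cone is bounded by the
hyperbola $\tau\tau'=1$, and the $(-2)$-curve cuts along the chord lying
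over the given interval. In \S 2 we string such surfaces together along
their pencils. Each one raises the dimension by one, and acts on the nef
threshold by a M\"obius transformation. In \S 3 we choose the intervals,
guided by a rapidly converging continued fraction, so that the distance
from the threshold to a rational number of small height is raised to the
power $4/3$ at the cost of a bounded number of surfaces.

Several of the ingredients are classical. The control of $(-2)$-curves by
placing points on a cubic goes back to Looijenga \cite{Lo} and Harbourne
\cite{Ha}. The closest precedent we know for \S 1 is the work of Lesieutre
\cite{Le}, who used ten-point blow-ups having a single $(-2)$-curve to show
that nefness of $\RR$-divisors is not an open condition. The pencils are
those of Halphen (cf.\ \cite{CD}), and the approximation lemma in \S 3 is
proved by the method of Davenport and Heilbronn \cite{DH}.

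\subsection*{Examples} Here are three concrete consequences. Throughout,
$n$ and $d$ are as in the Theorem.

\noi\textbf{Example 1.} Consider the division theorem of \cite{EL} on our
pair $(X,L)$. The order of vanishing it requires is at most $(n+1)d$, but
by the Corollary its positivity hypothesis (EL) fails until $k$ is about
$d^{2^{cn}}$. (We do not assert that division itself fails in this range.)

\noi\textbf{Example 2.} Let $R=\bigoplus_{m\ge0}H^0(X,\OO_X(mL))$. This is
a normal graded domain of dimension $n+1$, non-singular away from the
vertex, whose Hilbert polynomial has leading coefficient at most $d/n!$. By
(ii), the radical of the ideal generated by $R_m$ for
$1\le m\le d^{2^{cn}}$ is not the irrelevant ideal. So every homogeneous
system of parameters of $R$, and a fortiori every set of homogeneous
algebra generators, involves an element of doubly exponential degree.

\noi\textbf{Example 3.} Changing one sign in the construction shows that
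nefness cannot be tested on curves of singly exponential degree. There is a
smooth projective $n$-fold with an ample divisor $H$ and a divisor $L$, all
top intersection numbers among $H$, $L$ and the canonical class being at
most $d$ in absolute value, such that $L$ is not nef, and yet
$L\cdot C\ge0$ for every curve $C$ with $H\cdot C\le d^{2^{cn}}$. See
Remark \ref{negative}.

\section{Notation and Conventions}

\noi(0.1). The ground field is the field of complex numbers. Line bundles
and divisors are both written additively, and $\equiv$ denotes numerical
equivalence. Pull-backs under the projections of a fibre product are often
left implicit.

\noi(0.2). A \emph{Farey interval} is an open interval
$(a_1/b_1,\,a_2/b_2)$, where the $a_i$ and $b_i$ are positive integers with
$a_2b_1-a_1b_2=1$. The maps $x\mapsto x+1$ and $x\mapsto1/x$ take Farey
intervals to Farey intervals.

\noi(0.3). For statement (iii) of the Theorem and part (b) of the Corollary
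we use the criterion of Angehrn and Siu \cite{AS}:

\begin{nctheorem}
Let $B$ be an ample divisor on a smooth projective $n$-fold $X$. If
$B^j\cdot Z>\binom{n+1}{2}^j$ for every subvariety $Z$ of dimension $j>0$,
then $K_X+B$ is globally generated.
\end{nctheorem}

\noi(0.4). We write $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$. The constants implied
by $O$, $\ll$ and $\asymp$ are absolute unless the contrary is stated. We
need van der Corput's estimate (\cite{Ti}, Theorems 5.9, 5.11 and 5.13):

\begin{nctheorem}
Let $p\ge2$ be an integer and put $P=2^{p-1}$. Let $g$ be a smooth real
function on an interval of length $N\ge1$, with
$0<\lambda\le|g^{(p)}|\le h\lambda$. Then, summing over the integers $j$ of
the interval,
\[
\frac1N\Big|\sum_j\ee(g(j))\Big|\ \ll_{p,h}\
\lambda^{1/(2P-2)}+N^{-2/P}\lambda^{-1/(2P-2)} .
\]
\end{nctheorem}

\section{Rational Surfaces with a Prescribed Wall}

This section is devoted to the surfaces from which our varieties are built.
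They are all blow-ups of $\PP^2$ at ten distinct points
$p_1,\dots,p_{10}$, and we identify their Picard groups by means of the
usual basis $h,e_1,\dots,e_{10}$. The canonical class is
$K=-3h+\sum e_i$, with $K^2=-1$. In the even lattice $K^\perp$ consider
\[
f=-K+e_{10},\qquad f'=-K+e_9,\qquad u=e_1-e_2,\qquad v=e_1-e_3 .
\]
The first two classes are orthogonal to the last two, and
\[
f^2=f'^2=0,\quad f\cdot f'=1,\qquad u^2=v^2=-2,\quad u\cdot v=-1 .
\]
In particular $K^\perp=\langle f,f'\rangle\oplus V$, where $V$ is the
orthogonal complement of $f$ and $f'$ in $K^\perp$, of rank $8$.

We shall be concerned with the classes
\[ P=P(\tau,\tau')=\tau f+\tau'f'+u, \]
with $\tau,\tau'$ positive rational numbers. One has $P\cdot K=0$,
$P\cdot h>0$ and $P^2=2(\tau\tau'-1)$. Call $P$ \emph{positive} if
$\tau\tau'>1$.

Now fix a Farey interval $J=(\mu_1,\mu_2)=(a_1/b_1,a_2/b_2)$. Put
\[ \alpha=a_1a_2,\qquad \beta=b_1b_2,\qquad t=a_1b_2\ge1, \]
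so that $\alpha\beta=t(t+1)$. The class $w=tu+v\in V$ is primitive, with
$w^2=-2(t^2+t+1)$ and $u\cdot w=-(2t+1)$. Therefore
\[ \rho=\alpha f+\beta f'+w \]
satisfies $\rho^2=-2$, $\rho\cdot K=0$, $\rho\cdot f=\beta$,
$\rho\cdot f'=\alpha$, and
\begin{equation}\label{wall}
P(\tau,\tau')\cdot\rho=\beta\tau+\alpha\tau'-(2t+1)
=\beta\,\big(\tau+\mu_1\mu_2\tau'-\mu_1-\mu_2\big).
\end{equation}
Thus the wall $P\cdot\rho=0$ is the line meeting the hyperbola
$\tau\tau'=1$ at $\tau=\mu_1$ and $\tau=\mu_2$. Along it
\begin{equation}\label{chord}
\mu_1\mu_2(\tau\tau'-1)=(\tau-\mu_1)(\mu_2-\tau),
\end{equation}
so the points of the wall with $\tau\in J$ are positive.

\begin{proposition}\label{surface}
For every Farey interval $J$ there is a blow-up $Y=Y(J)$ of $\PP^2$ at ten
distinct points such that:
\begin{enumerate}
\item[(i).] $|3f|$ and $|3f'|$ are base-point free pencils, and the
morphisms $\phi,\phi':Y\lra\PP^1$ they define have connected fibres.
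\item[(ii).] $\rho$ is the class of an irreducible curve $R\subset Y$.
\item[(iii).] Every positive class $P=P(\tau,\tau')$ with
$0<P\cdot\rho<\sqrt{P^2}$ is ample.
\end{enumerate}
\end{proposition}

We first put the points on a cubic, where the negative curves are easy to
list. The cubic itself is orthogonal to every $P$, so we then have to
deform it away.

Let $\Gamma$ be a smooth plane cubic, with a flex as origin. A ten-tuple
$p\in\Gamma^{10}$ determines a homomorphism
\[
\chi_p:K^\perp\lra\Pic^0(\Gamma)=\Gamma,\qquad
m_0h-\sum m_ie_i\ \longmapsto\ \OO_\Gamma(m_0)\big(-\sum m_ip_i\big).
\]
The coefficients $m_1,\dots,m_{10}$ embed $K^\perp$ in $\ZZ^{10}$ with
finite index, so $p\mapsto\chi_p$ is an isogeny from $\Gamma^{10}$ onto
$\Hom(K^\perp,\Gamma)$. When the $p_i$ are distinct we write $Y_p$ for the
blow-up, and again $\Gamma$ for the proper transform of the cubic, which
has class $-K$.

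\begin{lemma}\label{curves}
Let $C\ne\Gamma$ be an irreducible curve on $Y_p$. Then either
$P\cdot C>0$ for every positive $P$, or else $C^2=-2$ and the class of $C$
lies in $\ker\chi_p$.
\end{lemma}

\begin{proof}
Put $k=\Gamma\cdot C\ge0$. By adjunction $C^2\ge k-2$, whence
\[ (C+k\Gamma)^2=C^2+k^2\ge k^2+k-2 . \]
If the non-zero effective divisor $C+k\Gamma$ has non-negative square, then
$P\cdot C=P\cdot(C+k\Gamma)>0$ by the Hodge index theorem. Otherwise $k=0$
and $C^2=-2$. In that case $C$ is disjoint from $\Gamma$, so
$\chi_p(C)=0$.
\end{proof}

\begin{lemma}\label{special}
There is a ten-tuple $p^0\in\Gamma^{10}$ of distinct points such that
$\chi_{p^0}(f)$ and $\chi_{p^0}(f')$ have order $3$, and such that
$Y_0=Y_{p^0}$ has the following two properties.
\begin{enumerate}
\item[(i).] The class $\rho$ is effective.
\item[(ii).] If $P$ is positive and $P\cdot\rho<\sqrt{P^2}$, then
$P\cdot C>0$ for every irreducible curve $C$ whose class is neither $-K$
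nor $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $w$ is primitive, the quotient of $K^\perp$ by
$\Lambda=\langle3f,3f',\rho\rangle$ is isomorphic to
$(\ZZ/3)^2\oplus\ZZ^7$. This group embeds in $\Gamma$, so we can choose
$p^0$ with $\ker\chi_{p^0}=\Lambda$. An element
$\gamma=af+bf'+jw$ of $\Lambda$ has square $-2$ exactly when
\begin{equation}\label{root}
ab=j^2(t^2+t+1)-1 .
\end{equation}
If $j=0$ then $a$ is divisible by $3$, and \eqref{root} cannot hold. So
$\gamma^2=-2$ forces $j\ne0$ and $ab\ge2$. As $a=\gamma\cdot f'$ and
$b=\gamma\cdot f$, no class $e_i-e_k$ with $i\ne k$ lies in $\Lambda$.
Hence the ten points are distinct.

For (i), note that $\rho\cdot h>0$, so that $H^2(\rho)=H^2(K+\rho)=0$ by
duality. The exact sequence
\[ 0\lra\OO_{Y_0}(K+\rho)\lra\OO_{Y_0}(\rho)\lra\OO_\Gamma\lra0 \]
shows that $H^1(\rho)$ surjects onto $H^1(\OO_\Gamma)\ne0$. But
$h^0(\rho)=h^1(\rho)$ by Riemann--Roch.

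For (ii) we may assume by Lemma \ref{curves} that the class
$C=af+bf'+jw$ lies in $\Lambda$ and satisfies \eqref{root}. Since $ab>0$
and $3(a+b)=C\cdot h\ge0$, both $a$ and $b$ are positive. Then
\[
P\cdot C=\tau b+\tau'a-j(2t+1)>2\sqrt{ab}-j(2t+1),
\]
while $4ab=j^2(2t+1)^2+3j^2-4$. This settles every case except $j=1$. If
$j=1$ then $ab=\alpha\beta$, and $a-\alpha$ and $b-\beta$ are multiples of
$3$. As $C\ne\rho$ they are non-zero and of opposite signs. Thus
$(C-\rho)^2\le-18$, and so $(C+\rho)^2=-8-(C-\rho)^2\ge10$. The Hodge index
theorem now gives $P\cdot(C+\rho)\ge\sqrt{10P^2}>P\cdot\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{surface}]
Let $U\subset(\PP^2)^{10}$ be the open set of ten-tuples of distinct points
such that there is a unique cubic $G$ through the points other than
$p_{10}$, a unique cubic $G'$ through the points other than $p_9$, and both
are smooth. It contains $p^0$, since a second cubic through one of these
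sets of nine points would make $\chi_{p^0}(f)$ or $\chi_{p^0}(f')$ trivial.
Let $T\subset U$ be the closed subset defined by three conditions:
\begin{enumerate}
\item[(a)] $\OO_G(3)(-\sum_{i\ne10}p_i)$ has order $3$;
\item[(b)] $\OO_{G'}(3)(-\sum_{i\ne9}p_i)$ has order $3$;
\item[(c)] $\rho$ is effective on the blow-up.
\end{enumerate}
Then $p^0\in T$. Each condition is locally the vanishing of a single
function. For (a) and (b) this is because the points of order $3$ form a
divisor in a smooth family of elliptic curves. For (c), we have
$h^2(\rho)=0$ and $h^0(\rho)=h^1(\rho)$ on every blow-up. So the cohomology
of $\rho$ is computed locally on $U$ by a square matrix, and (c) is the
vanishing of its determinant. Consequently every component of $T$ has
dimension at least $17$.

Let $T_0\subset T$ be the closed subset where all ten points lie on one
cubic, necessarily equal to $G$. We claim that $\dim T_0\le16$. Cubics
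depend on $9$ parameters, so it is enough to show that
$T\cap\Gamma^{10}$ has dimension at most $7$ for any smooth cubic $\Gamma$.
Conditions (a) and (b) cut out in $\Gamma^{10}$ finitely many translates of
an abelian subvariety of dimension $8$, each mapping onto $\Hom(V,\Gamma)$.
At a very general point $p$ of such a translate $\chi_p$ is injective on
$V$, and therefore $\ker\chi_p\subset\langle f,f'\rangle$. Suppose that
this point lies in $U$. The only classes of square $-2$ in
$\langle f,f'\rangle$ are $\pm(e_9-e_{10})$, and they are not in the kernel
because $p_9\ne p_{10}$. So by Lemma \ref{curves}, a positive class $P$ has
positive degree on every irreducible curve other than $\Gamma$. Taking $P$
on the wall, we see that $\rho$ is not effective. Thus $p\notin T$, which
proves the claim.

Now let $T_1$ be a component of $T$ through $p^0$, and let $Y$ be the
blow-up at a very general point of $T_1$. By the claim the ten points do
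not lie on a cubic. By semicontinuity, every class that is effective on $Y$
is effective on $Y_0$.

The proper transform of $G$, which we again call $G$, is an elliptic curve
of class $f$, and $\OO_G(G)$ has order $3$. Restricting $\OO_Y(jG)$ to $G$
for $j=1,2,3$, one finds that $h^0(2G)=1$ and $h^1(2G)=0$, and then that
$|3G|$ is a pencil having a member disjoint from $G$. So it is base-point
free. Since $Y$ is rational, the Stein factorization of $\phi$ passes
through $\PP^1$, and it is trivial because $h^0(3G)=2$. The same applies to
$f'$, and this gives (i).

Next, no irreducible curve on $Y$ has class $-kK$ with $k\ge1$. Such a
curve would be disjoint from $G$. Then $\OO_G(-kK)=\OO_G(kG)$ would be
trivial, so that $k\ge3$. But the arithmetic genus $1-\binom k2$ of the
curve would then be negative.

Finally, let $C$ be any irreducible curve on $Y$. Its class is effective on
$Y_0$, so we can write it as
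\[ a\rho-bK+C',\qquad a,b\ge0, \]
where $C'$ is a (possibly empty) sum of classes to which Lemma
\ref{special}(ii) applies. If $P$ is as in (iii), it follows that
$P\cdot C>0$ unless $C$ has class $-bK$, a possibility we have just
excluded. So $P$ is ample by Nakai's criterion. If instead $P$ is positive
and lies on the wall, then $P$ is nef on $Y$, and $P\cdot C=0$ implies
$C'=0$. So each component of an effective divisor of class $\rho$ has class
$a\rho-bK$ with integers $a,b\ge0$. As $\rho$ and $K$ are linearly
independent, the divisor is reduced and irreducible. This is (ii).
\end{proof}

\begin{example}
For $J=(1,2)$, the curve $R$ is the proper transform of a rational plane
curve of degree $9$ with multiplicities $(1,4,4,3,3,3,3,3,2,1)$. In general
$R$ has degree $3(\alpha+\beta)$, which is unbounded. By contrast $\phi$
and $\phi'$ are given by pencils of curves of degree $9$, whatever the
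interval.
\end{example}

\section{Fibre Products}

We now assemble the surfaces of \S 1 into a variety of large dimension. The
gluing identifies the class $f'$ on each surface with the class $f$ on the
next. So in a sum of classes $P(\tau_i,\tau_i')$ only the combinations
$\tau_i'+\tau_{i+1}$ are visible, apart from the two ends. We shall make
these all equal to $2$, up to a tiny error in the middle, although the
individual terms have enormous denominators.

The following maps do the bookkeeping. Given a Farey interval $I=(a,b)$ and
an integer $i\ge1$, write $A=a+i$ and $B=b+i$, and define $\Phi_{i,I}$ by
\begin{equation}\label{Phi}
\Phi_{i,I}(x)+i+1=\frac{(A+1)(B+1)(x+i)}{AB+x+i}.
\end{equation}
This is an increasing M\"obius transformation of $I$ onto itself, defined
over the rationals. If $y=\Phi_{i,I}(x)$, a direct calculation gives
\begin{equation}\label{move}
y-x=\frac{(x-a)(b-x)}{AB+x+i}=\frac{(y-a)(b-y)}{AB+A+B-y-i}.
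\end{equation}

By a \emph{chain} of length $2r$ we mean a sequence of Farey intervals
$I_1,\dots,I_{2r}$ together with rational numbers $x_i,y_i\in I_i$ such
that
\[
y_i=\Phi_{i,I_i}(x_i)\ \text{ for all } i,\qquad
x_{i+1}=y_i\ \text{ for } i\ne r,\ i<2r .
\]
Its \emph{gap} is the number $g=x_{r+1}-y_r$. Put
\[
\tau_i=1+\frac1{x_i+i},\qquad \tau_i'=1-\frac1{y_i+i+1}.
\]
The \emph{denominator} of the chain is the least positive integer $\ell$
for which $\ell\tau_1$ and $\ell\tau'_{2r}$ are integers. Observe that it
depends only on the two ends $x_1$ and $y_{2r}$.

\begin{proposition}\label{product}
Suppose given a chain of length $2r$ with gap $g$ and denominator $\ell$,
where $0<\ell|g|\le1$. Then for every $n\ge2r+1$ there is a smooth
projective $n$-fold $X$, with a divisor $L$ and an ample divisor $H$, such
that:
\begin{enumerate}
\item[(i).] Every top intersection number among $L$, $H$ and $K_X$ is at
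most $(10^4n\ell)^n$ in absolute value.
\item[(ii).] If $g>0$ then $L$ is ample, and some curve in $X$ lies in the
base locus of $|mL|$ for all $m$ with $1\le m\le1/(\ell g)$.
\item[(iii).] If $g<0$ then $L$ is not nef, and every irreducible curve
$C'$ with $L\cdot C'<0$ has $H\cdot C'\ge1/(\ell|g|)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume until the last paragraph that $n=2r+1$. Let $J_i$ be the image of
$I_i$ under $x\mapsto1+1/(x+i)$. It is a Farey interval containing
$\tau_i$. Let $Y_i=Y(J_i)$, with its pencils $\phi_i,\phi_i'$ and its curve
$R_i$, and set $P_i=P(\tau_i,\tau_i')$. In the notation of \eqref{Phi} the
endpoints of $J_i$ are $1+1/B$ and $1+1/A$. So by \eqref{wall} the equation
$P_i\cdot R_i=0$ reads
\[
\frac1{x_i+i}+\frac1{AB}=\frac{(A+1)(B+1)}{AB\,(y_i+i+1)},
\]
and this is precisely \eqref{Phi}. Thus $P_i$ lies on the wall, and it is
positive by \eqref{chord}.

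Fix an elliptic curve $E$ with a double cover $\pi:E\lra\PP^1$. Let
$X^\flat\subset Y_1\times\dots\times Y_{2r}$ be defined by the equations
$\phi_i'=\phi_{i+1}$ for $1\le i<2r$. Denote by $\psi:X^\flat\lra\PP^1$ the
middle map $\phi_r'=\phi_{r+1}$, and put
\[ X=E\times_{\PP^1}X^\flat,\qquad F=\psi^*\OO_{\PP^1}(1). \]
One obtains $X$ from $E$ by attaching $Y_r,Y_{r-1},\dots,Y_1$ and then
$Y_{r+1},\dots,Y_{2r}$, each by a fibre product over $\PP^1$. At every step
we compose the pencil along which the new surface is attached with a
general automorphism of $\PP^1$. By Kleiman's transversality theorem
\cite{Kl} all the successive fibre products are smooth of the expected
dimension. They are connected because the pencils have connected fibres.
So $X$ is a smooth projective variety of dimension $2r+1$, and its map to
$\prod Y_i$ is finite.

Write $f_i,f_i',u_i$ for the classes coming from $Y_i$. On $X^\flat$ and on
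$X$ we have $f_i'\equiv f_{i+1}$ and $F\equiv3f_{r+1}$. Moreover
$\tau_i'+\tau_{i+1}=2$ for $i\ne r$, while $\tau_r'+\tau_{r+1}=2-\delta$
with
\[ \delta=\frac{g}{(y_r+r+1)(x_{r+1}+r+1)} . \]
Consider on $\prod Y_i$ the integral divisor
\[
L_0=\ell\Big(\tau_1f_1+2\sum_{i=2}^{2r}f_i+\tau'_{2r}f'_{2r}
+\sum_{i=1}^{2r}u_i\Big).
\]
Choose $\eta\in\Pic^0(E)$ of infinite order, and define $L=L_0+\eta$ and
$H=L+F$ on $X$. The relations just noted give
\begin{equation}\label{class}
L_0\equiv\ell\sum_iP_i+\frac{\ell\delta}{3}F
\qquad\text{on } X^\flat \text{ and on } X .
\end{equation}

We claim that $\sum P_i+\varepsilon F$ is ample on $X$ for every rational
$\varepsilon>0$. Choose rational numbers $\epsilon_i,\epsilon_i'$ with
\[
(\epsilon_if_i+\epsilon_i'f_i')\cdot R_i>0,\qquad
\epsilon_1=\epsilon'_{2r}=0,\qquad
\epsilon_i'+\epsilon_{i+1}=0\ \text{ for } i\ne r .
\]
Since $f_i$ and $f_i'$ both have positive degree on $R_i$, this can be done
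by working inwards from the two ends. After multiplying all these numbers
by one small positive factor, we may suppose that
$\epsilon_r'+\epsilon_{r+1}\le3\varepsilon$, and that each
$P_i+\epsilon_if_i+\epsilon_i'f_i'$ is ample by Proposition
\ref{surface}(iii). The sum of these classes is ample on $\prod Y_i$, hence
on $X$, where it is numerically equivalent to
$\sum P_i+\frac13(\epsilon_r'+\epsilon_{r+1})F$. As $F$ is nef, the claim
follows. In particular $\sum P_i$ is nef, $H$ is ample, and $L$ is ample
if $g>0$.

Each $R_i$ is finite and flat over $\PP^1$ by way of either pencil. So
$R_1\times_{\PP^1}\dots\times_{\PP^1}R_{2r}\subset X^\flat$ contains an
irreducible curve $C$ with $F\cdot C>0$. Every $P_i$ has degree zero on
$C$, and therefore
\begin{equation}\label{degree}
L_0\cdot C=\frac{\ell\delta}3\,F\cdot C .
\end{equation}
Let $Z=E\times_{\PP^1}C\subset X$. For $m\ge1$ the rank two bundle
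$\pi_*\OO_E(m\eta)$ on $\PP^1$ has no cohomology, so it is
$\OO_{\PP^1}(-1)^{\oplus2}$. By base change and the projection formula,
\[
H^0\big(Z,\OO_Z(mL)\big)=H^0\big(C,\OO_C(mL_0-F)\big)^{\oplus2}.
\]
By \eqref{degree} this group vanishes when $m\ell\delta<3$, and then $Z$
lies in the base locus of $|mL|$. Since $|\delta|\le|g|$, this proves (ii).

If $g<0$, then \eqref{degree} shows that $L$ is not nef. Put
$\kappa=\ell|\delta|/3\le1/3$, so that $L+\kappa F$ is nef by
\eqref{class}. If $L\cdot C'\le-1$, then $F\cdot C'\ge1/\kappa$ and
\[ H\cdot C'\ge(1-\kappa)F\cdot C'\ge\frac2{\ell|\delta|}. \]
This gives (iii).

It remains to estimate the intersection numbers, and to allow any
$n\ge2r+1$. Replace $X$ by its product with $(\PP^1)^{n-2r-1}$, and add
$\OO(1,\dots,1)$ to both $L$ and $H$. The arguments for (ii) and (iii) are
unaffected. Now $X$ is a complete intersection in
\[ W=E\times\prod Y_i\times(\PP^1)^{n-2r-1} \]
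of $2r$ divisors $D_j$, whose classes are the $3f_i'+3f_{i+1}$ and
$\pi^*\OO(1)+3f_r'$. Express divisor classes on $W$ in terms of the point
classes of the one-dimensional factors and the classes
$h,e_1,\dots,e_{10}$ of the $Y_i$, and let $\|\cdot\|$ be the sum of the
absolute values of the coefficients. A top-degree monomial in these
generators equals $0$ or $\pm1$, so any intersection number on $W$ is
bounded by the product of the norms. We have $\|f\|=\|f'\|=12$ and
$\|K\|=13$. Hence $\|D_j\|\le72$, and each of $L$,
$H=L+\pi^*\OO(1)$ and $K_W+\sum D_j$ has norm at most $85n\ell$. By
adjunction the numbers in (i) are at most $72^n(85n\ell)^n$, as required.
\end{proof}

\section{Chains with Small Gap}

What is left is a question in Diophantine approximation: we need chains
whose gap is doubly exponentially small compared with their denominator.
Throughout this section $s=1600$.

\begin{proposition}\label{chains}
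There is an absolute constant $q_*$ with the following property. For all
integers $k\ge1$ and $q\ge q_*$, and either sign $\sigma=\pm1$, there is a
chain of length $2r=2sk$ whose denominator and gap satisfy
\[
\ell\le4(2r+1)^6q^{10},\qquad 0<\sigma g\le q^{-4(4/3)^k}.
\]
\end{proposition}

The Farey intervals having a given endpoint move points by amounts that
form, in essence, a harmonic progression. So we begin by showing that sums
of a bounded number of terms of such progressions are very dense.

\begin{lemma}\label{dense}
There is an absolute constant $N_*$ such that the following holds. Let
$N\ge N_*$ be an integer, let $\theta\in[0,1]$ and
$\omega_1,\dots,\omega_s\in[\frac14,1]$, and let $y$ be a real number with
$|y-\frac34\sum\omega_i|\le1$. Then there are integers $j_i\in[N,2N)$ such
that
\[
\Big|\sum_{i=1}^s\frac{\omega_iN}{j_i+\theta}-y\Big|\le N^{-5}.
\]
\end{lemma}

\begin{proof}
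Put
\[
S(z)=\frac1N\sum_{N\le j<2N}\ee\Big(\frac{zN}{j+\theta}\Big),\qquad
S_0(z)=\int_1^2\ee(z/x)\,dx .
\]
Both are bounded by $1$. Comparing the sum with the integral gives
$|S(z)-S_0(z)|\ll|z|/N$, and integration by parts gives
$|S_0(z)|\ll1/|z|$. Furthermore
\begin{equation}\label{vdc}
|S(z)|\ll N^{-1/256}\qquad\text{for }\ \tfrac14N^{1/4}\le|z|\le N^6 .
\end{equation}
Indeed, choose $p\in\{2,\dots,7\}$ so that $\lambda=|z|N^{-p}$ lies between
$\frac14N^{-7/4}$ and $N^{-3/4}$. The $p$-th derivative of $zN/(x+\theta)$
has size $\asymp\lambda$ on $[N,2N]$. As $2\le P\le64$, the two terms in
(0.4) are $O(N^{-1/168})$ and $O(N^{-1/(4P)})$ respectively.

Fix a smooth function $\varphi\ge0$, supported in $[-1,1]$ and of integral
$1$, with Fourier transform $\hat\varphi$. By Fourier inversion
\begin{multline*}
N^{5-s}\sum_{j_1,\dots,j_s}
\varphi\Big(N^5\Big(\sum_i\frac{\omega_iN}{j_i+\theta}-y\Big)\Big)\\
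=\int_\RR\hat\varphi(N^{-5}z)\,\ee(-yz)\prod_iS(\omega_iz)\,dz ,
\end{multline*}
and it suffices to show that this is positive. The range $|z|\ge N^6$
contributes $o(1)$, because $\hat\varphi$ decays rapidly. The range
$N^{1/4}\le|z|\le N^6$ contributes $O(N^{6-s/256})=O(N^{-1/4})$ by
\eqref{vdc}. For $|z|\le N^{1/4}$ we may replace $\hat\varphi$ by $1$ and
$S$ by $S_0$, with a total error $O(N^{-1/2})$. So, uniformly in all the
data, the expression equals
\[ \int_\RR\ee(-yz)\prod_iS_0(\omega_iz)\,dz+o(1). \]
This integral is the value at $y$ of the density of $\sum\omega_i/U_i$,
where the $U_i$ are independent and uniformly distributed on $[1,2]$. The
density of $\omega_i/U_i$ is at least $1$ on $[\omega_i/2,\omega_i]$, and
in particular within distance $\frac1{16}$ of $\frac34\omega_i$. Hence the
integral is at least the minimum over $[-1,1]$ of the $s$-fold convolution
of the characteristic function of $[-\frac1{16},\frac1{16}]$. That minimum
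is a positive absolute constant, since $s>16$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chains}]
We shall steer the two halves of the chain towards one irrational number
$\xi$, from opposite sides. The implied constants below do not depend on
$k$ or $q$.

Define $\xi$ by the continued fraction
\[
\xi=[\,2r;\ q,\ 4N_1,\ 4N_2,\ \dots],\qquad
N_\nu=\lfloor q_\nu^{1/3}\rfloor,
\]
where $p_\nu/q_\nu$ denotes the $\nu$-th convergent. Thus $q_0=1$, $q_1=q$
and $q_{\nu+1}=4N_\nu q_\nu+q_{\nu-1}$, so that
\begin{equation}\label{growth}
q_\nu^{4/3}\le q_{\nu+1}\le5q_\nu^{4/3}\qquad(\nu\ge1).
\end{equation}
Since $2r<\xi<2r+1$, the weights
\[ \omega_i=\frac{(2r+1)^2}{(\xi+i)(\xi+i+1)}\qquad(1\le i\le2r) \]
lie in $[\frac14,1]$.

For $\nu\ge1$ and $z>0$ put
\[
\theta_\nu=\frac{q_{\nu-1}}{q_\nu},\qquad
M_\nu(z)=\frac{zp_\nu+p_{\nu-1}}{zq_\nu+q_{\nu-1}}.
\]
The points $M_\nu(z)$ all lie on the same side of $p_\nu/q_\nu$, at
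distance $1/(q_\nu^2(z+\theta_\nu))$ from it. Moreover
$\xi=M_\nu(\zeta_\nu)$, where the complete quotient $\zeta_\nu$ lies
between $4N_\nu$ and $4N_\nu+1$. Set
\[
\gamma_\nu=\frac{N_\nu}{\zeta_\nu+\theta_\nu}\in
\big(\tfrac15,\tfrac14\big),\qquad
\lambda_\nu=\frac{\gamma_\nu}{(2r+1)^2q_\nu^4N_\nu^2}.
\]
The number $\lambda_\nu$ will be the unit of length at the $\nu$-th stage.
By \eqref{growth},
\begin{equation}\label{ratio}
\lambda_\nu\asymp(2r+1)^{-2}q_\nu^{-14/3},\qquad
\lambda_{\nu+1}/\lambda_\nu\asymp q_\nu^{-14/9}.
\end{equation}

For an integer $j\in[N_\nu,2N_\nu)$, let $I(\nu,j)\subset(2r,2r+1)$ be the
Farey interval with endpoints $p_\nu/q_\nu$ and $M_\nu(j)$. It contains
$\xi$, and the distances from $\xi$ to its endpoints are
\[
\frac{\gamma_\nu}{q_\nu^2N_\nu}\qquad\text{and}\qquad
\frac1{q_\nu^2N_\nu}\Big(\frac{N_\nu}{j+\theta_\nu}-\gamma_\nu\Big).
\]
Both are $\asymp q_\nu^{-2}N_\nu^{-1}$. Suppose that $x$ is a point with
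$|x-\xi|\le3s\lambda_\nu$. For $q$ large it lies in $I(\nu,j)$, and its
distances to the endpoints differ from those of $\xi$ by factors
$1+O(q_\nu^{-2})$. Up to such factors, both denominators in \eqref{move}
equal $(\xi+i)(\xi+i+1)$. Therefore $\Phi_{i,I(\nu,j)}$ moves $x$ to the
right, and its inverse moves $x$ to the left, by an amount
\begin{equation}\label{step}
\lambda_\nu\Big(\frac{\omega_iN_\nu}{j+\theta_\nu}-\omega_i\gamma_\nu
+O(q_\nu^{-2})\Big).
\end{equation}
This amount is at most $\lambda_\nu$ when $q$ is large.

We now construct the first half of the chain. Divide the indices
$1,\dots,r$ into $k$ consecutive blocks $B_1,\dots,B_k$ of size $s$, and
put
\[
t_\nu=\big(\tfrac34-\gamma_\nu\big)\sum_{i\in B_\nu}\omega_i
\quad(1\le\nu\le k),\qquad t_{k+1}=\sigma .
\]
Note that $|t_\nu|\le s$. Write $x^{(\nu)}$ for the point reached just
before block $B_\nu$, so that $x^{(1)}=x_1$ and $x^{(k+1)}=y_r$. We will
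arrange inductively that
\begin{equation}\label{invariant}
\big|\,\xi-x^{(\nu)}-t_\nu\lambda_\nu\,\big|\le\tfrac12\lambda_\nu .
\end{equation}
For $\nu=1$ this can be achieved with $x_1\in\frac1Q\ZZ$, where
$Q=\lceil1/\lambda_1\rceil$. By \eqref{ratio}, $Q\le(2r+1)^2q^5$ for large
$q$.

Assume \eqref{invariant} for some $\nu\le k$, and set
\[
y=\frac{\xi-x^{(\nu)}-t_{\nu+1}\lambda_{\nu+1}}{\lambda_\nu}
+\gamma_\nu\sum_{i\in B_\nu}\omega_i .
\]
By \eqref{invariant} and \eqref{ratio},
$|y-\frac34\sum_{i\in B_\nu}\omega_i|\le1$ for large $q$. Apply Lemma
\ref{dense} to $y$, with $N=N_\nu$, $\theta=\theta_\nu$ and the weights
$\omega_i$ for $i\in B_\nu$. It provides integers $j_i$, and we take
$I_i=I(\nu,j_i)$. The point $x^{(\nu)}$ is within $(s+1)\lambda_\nu$ of
$\xi$, and each of the $s$ steps moves it by at most $\lambda_\nu$. So
\eqref{step} is valid throughout the block, and adding up the steps gives
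\[
\xi-x^{(\nu+1)}=t_{\nu+1}\lambda_{\nu+1}
+O\big(\lambda_\nu(N_\nu^{-5}+q_\nu^{-2})\big).
\]
The error is $O(\lambda_\nu q_\nu^{-15/9})$, which by \eqref{ratio} is
$O(\lambda_{\nu+1}q_\nu^{-1/9})$. Once $q$ exceeds an absolute constant it
is at most $\frac12\lambda_{\nu+1}$, and this completes the induction.

The second half is constructed in the same way, running backwards. One
starts from a point $y_{2r}\in\frac1Q\ZZ$ to the right of $\xi$, divides
the indices $2r,2r-1,\dots,r+1$ into blocks, and applies the inverse maps.
The argument is unchanged except that $x^{(\nu)}-\xi$ replaces
$\xi-x^{(\nu)}$.

At the end both $\xi-y_r$ and $x_{r+1}-\xi$ are within
$\frac12\lambda_{k+1}$ of $\sigma\lambda_{k+1}$. Hence
\[
0<\sigma g\le3\lambda_{k+1}\le q_{k+1}^{-4}\le q^{-4(4/3)^k}
\]
by \eqref{growth}. Finally, $\ell$ divides the product of the integers
$Q(x_1+1)$ and $Q(y_{2r}+2r+1)$, each of which is at most $2(2r+1)Q$.
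\end{proof}

\begin{proof}[Proof of the Theorem]
Given a large $n$ and $d\ge n^{20n}$, put
\[
q=\lfloor d^{1/(20n)}\rfloor\ge n,\qquad
k=\Big\lfloor\frac{n-1}{2s}\Big\rfloor .
\]
Proposition \ref{chains}, with $\sigma=1$, gives a chain of length at most
$n-1$ whose denominator satisfies $\ell\le4n^6q^{10}\le q^{17}$. Now
$q\ge d^{1/(40n)}$, and $\log_2(4/3)/3200>c$. So for $n$ beyond an absolute
constant,
\begin{equation}\label{final}
\frac1{\ell|g|}\ \ge\ q^{\,4(4/3)^k-17}\ \ge\ d^{\,(4/3)^k/(40n)}\
>\ d^{\,2^{cn}} .
\end{equation}
Proposition \ref{product} then produces a smooth $n$-fold $X_1$, an ample
divisor $L_1$, and a curve $Z$ lying in the base locus of $|mL_1|$ for all
$1\le m\le d^{2^{cn}}$. The intersection numbers of $L_1$ and $K_{X_1}$ are
at most $(10^4n\ell)^n\le q^{19n}$ in absolute value. Thus $(X_1,L_1)$
already satisfies (i) and (ii).

To obtain (iii) as well we pass to a cyclic cover. By (0.3), both
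$A=K_{X_1}+n^2L_1$ and $A-L_1$ are globally generated, so $A$ is also
ample. Let $\varpi:X\lra X_1$ be the cyclic cover of degree $n+1$ branched
along a smooth member of $|(n+1)A|$, and put $L=\varpi^*L_1$. Since
$K_X=\varpi^*(K_{X_1}+nA)$, the numbers $L^n$ and $|K_X\cdot L^{n-1}|$ are
at most $n^5q^{19n}\le d$. Moreover
\[
H^i\big(X,\OO_X(mL)\big)=\bigoplus_{j=0}^n
H^i\big(X_1,\OO_{X_1}(mL_1-jA)\big).
\]
Fix $m$ with $1\le m\le d^{2^{cn}}$. As $A$ is free, every section of
$mL_1-jA$ vanishes on $Z$, and so $\varpi^{-1}(Z)$ lies in the base locus
of $|mL|$. If $mL$ had no higher cohomology, then $mL_1$ would be
$0$-regular with respect to $A$. It would then be globally generated by
Mumford's theorem (\cite{La}, Theorem 1.8.5), a contradiction.
\end{proof}

\begin{remark}\label{negative}
Take $\sigma=-1$ instead, with the same $q$ and $k$. The estimate
\eqref{final} is unchanged, and parts (i) and (iii) of Proposition
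\ref{product} give the assertion of Example 3 in the Introduction.
\end{remark}

\begin{remark}
Nothing in the numerical description of $(X_1,L_1)$ records the intervals
$I_i$. They enter only through the positions of the points that are blown
up. Thus among complete intersections of one fixed and rather simple type,
the nef threshold takes values of doubly exponential height.
\end{remark}

\begin{remark}
The smallness of $c$ comes mainly from the number $s$ of summands in Lemma
\ref{dense}, and better estimates for exponential sums would improve it.
Reaching the exponent $2^n$ of \cite{Siu2} along these lines would require
the gap to be squared by each additional surface. We do not know whether
this can happen.
\end{remark}

\end{document}
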